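\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HN}{\mathbb{H}^N}
\newcommand{\dV}{\,{\rm d}V}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up surfaces and stability on the hyperbolic space]{Everywhere regularity of the blow-up surface for $\Box u=|u|^p$ via stability on the hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the wave equation $\partial_t^2u-\Delta u=|u|^p$ in dimension $N\ge2$, with $1<p<\frac{N+3}{N-1}$. A solution that blows up is defined below the graph of a $1$-Lipschitz function $T$. Caffarelli and Friedman showed that this graph is $C^1$ and spacelike when $N\le3$ and the data force the solution to be monotone. For general data this was known when $N=1$. We prove it in every dimension and for all data in $H^1_{\rm loc}\times L^2_{\rm loc}$: one has
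$$T\in C^{1,\mu}_{\rm loc}(\R^N),\qquad |\nabla T|<1 .$$
Moreover, at every blow-up point the solution converges, exponentially fast in similarity variables, to a Lorentz transform of the ODE solution.

The same holds for the nonlinearity $|u|^{p-1}u$ near any blow-up point in whose backward light cone the solution is bounded below. The proof lifts the equation to the hyperbolic space and applies a stability inequality for sums of Poincar\'e--Sobolev bubbles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Because of the finite speed of propagation, a solution of a nonlinear wave equation survives its first singularity and continues up to a hypersurface. The regularity of this hypersurface is a free boundary problem which goes back to Caffarelli and Friedman \cite{CF85,CF86}. We study it for
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=f(u),\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)\in H^1_{\rm loc}(\R^N)\times L^2_{\rm loc}(\R^N),
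\end{equation}
where $u$ is real valued and $f(u)$ is either $|u|^p$ or $|u|^{p-1}u$. Throughout the article we work in the subconformal range
\begin{equation*}
\mbox{\bf (H)}\qquad\qquad N\ge2,\qquad 1<p<\frac{N+3}{N-1},
\end{equation*}
and we put
$$\beta=\frac2{p-1},\qquad \alpha=\beta-\frac{N-1}2>0,\qquad \kappa_0=(\beta(\beta+1))^{\beta/2}.$$

\medskip\noindent
{\bf The blow-up surface.} A solution of \eqref{NLW} is either global, or its maximal domain is
$$D=\{(x,t):0\le t<T(x)\}$$
for a $1$-Lipschitz function $T:\R^N\to(0,\infty)$, see \cite{Al}. In the second case we call $u$ a \emph{blow-up solution}. Three comments help to place the problem.
\begin{itemize}
\item[(i)] A point $x_0$ is \emph{non-characteristic} if $T(x)\ge T(x_0)-\theta|x-x_0|$ near $x_0$ for some $\theta<1$. Otherwise it is \emph{characteristic}.
\item[(ii)] For $f(u)=|u|^{p-1}u$ characteristic points do occur, and $T$ can have corners \cite{MZ12,MZ18}.
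\item[(iii)] For $f(u)=|u|^p$, the range {\bf (H)} contains all exponents below the Strauss exponent, for which arbitrarily small data can blow up \cite{John,Sid}.
\end{itemize}

\medskip\noindent
{\bf Similarity variables.} Let $B$ be the unit ball of $\R^N$ and $\rho(y)=(1-|y|^2)^\alpha$. For a vertex $P=(x_0,T_0)$ set
$$w_P(y,s)=e^{-\beta s}u(x_0+e^{-s}y,\,T_0-e^{-s}),\qquad y\in B .$$
When $P=(x,T(x))$ we write $w_x$, and likewise for other objects attached to $P$. The natural norm is
$$\|(q_1,q_2)\|_{\mathcal H}^2=\int_B\big(q_1^2+|\nabla q_1|^2-(y\cdot\nabla q_1)^2+q_2^2\big)\rho\dd y .$$
The Lorentz transforms of the ODE solution $\kappa_0(T_0-t)^{-\beta}$ correspond to the profiles
$$\kappa(d,y)=\kappa_0\frac{(1-|d|^2)^{\beta/2}}{(1+d\cdot y)^\beta},\qquad d\in B .$$

Let us recall what is known. For non-negative nonlinearities behaving like $u^p$, Caffarelli and Friedman proved that $T$ is $C^1$ and spacelike when $N=1$ \cite{CF85}. They did the same for $N=2,3$ under conditions on the data which make the solution increase along timelike directions \cite{CF86}. Their method allows every $p>1$, but it rests on this monotonicity and on the positivity of the fundamental solution.

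Merle and Zaag described the case $N=1$ for data in the energy space \cite{MZ07,MZ08,MZ12}. In particular they proved in \cite{MZ12} that there are no characteristic points if $f(u)=|u|^p$, or if $u\ge0$. H\"older continuity of $T'$ at non-characteristic points is due to Nouaili \cite{No}.

For $N\ge2$, the blow-up rate at non-characteristic points was determined in \cite{MZ03,MZ05}, after the work \cite{AM} on positive solutions. Concerning regularity there is the following conditional result, based on \cite{MZ16}.

\begin{theorema}[Merle--Zaag \cite{MZ15}]
Assume {\bf (H)} and $f(u)=|u|^{p-1}u$. Let $\mathcal R_0$ be the set of non-characteristic points $x$ such that $(w_x,\partial_sw_x)(s)\to\pm(\kappa(d(x),\cdot),0)$ in $\mathcal H$ for some $d(x)\in B$. Then $\mathcal R_0$ is open, $T$ is $C^1$ on $\mathcal R_0$, and $\nabla T=d$ there.
\end{theorema}

As explained in \cite{MZ15}, the one-dimensional program stops here because the stationary solutions in similarity variables are not classified, and that paper leaves open even whether $\mathcal R_0$ is non-empty. Other works construct solutions with a prescribed spacelike blow-up surface, or prove the stability of ODE blow-up \cite{CMZ,KL,Os}. We refer to \cite{Za} for a recent survey.

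Our first result settles the problem for $f(u)=|u|^p$ in the range {\bf (H)}. It assumes nothing about the size, sign, symmetry or monotonicity of the data.

\begin{theorem}\label{main1}
Assume {\bf (H)}. There exists $\mu=\mu(N,p)\in(0,1)$ such that every blow-up solution of \eqref{NLW} with $f(u)=|u|^p$ has the following properties.
\begin{itemize}
\item[(a)] $T\in C^{1,\mu}_{\rm loc}(\R^N)$ and $|\nabla T(x)|<1$ for every $x$. In particular there are no characteristic points.
\item[(b)] For every compact set $\mathcal K\subset\R^N$ there are $C$ and $s_1$ such that
$$\big\|(w_x,\partial_sw_x)(s)-(\kappa(\nabla T(x),\cdot),0)\big\|_{\mathcal H}\le Ce^{-\mu s}\qquad\mbox{for all }x\in\mathcal K,\ s\ge s_1 .$$
\end{itemize}
\end{theorem}

By (ii) above, this is false for the odd nonlinearity. Our second result shows that it can fail at a point only if the solution takes negative values of the size of the ODE rate in the backward light cone.

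\begin{theorem}\label{main2}
Assume {\bf (H)} and let $u$ be a blow-up solution of \eqref{NLW} with $f(u)=|u|^{p-1}u$. Suppose that
\begin{equation}\label{sign}
\liminf_{t\nearrow T(x_0)}\ (T(x_0)-t)^\beta\operatorname*{ess\,inf}_{|x-x_0|<T(x_0)-t}u(x,t)\ \ge\ 0 .
\end{equation}
Then {\rm (a)} and {\rm (b)} hold with $\R^N$ replaced by a neighborhood of $x_0$. In particular they hold on $\R^N$ if $u\ge0$.
\end{theorem}

\begin{corollary}\label{cor}
Assume {\bf (H)}, $N\in\{2,3\}$ and $f(u)=|u|^{p-1}u$. Suppose that the free wave with data $(u_0,u_1)$ is non-negative for $t\ge0$, as happens when $u_0\ge0$ and $u_1\ge|\nabla u_0|$. If $u$ blows up, then {\rm (a)} and {\rm (b)} hold on $\R^N$.
\end{corollary}

We do not treat the case $p\ge\frac{N+3}{N-1}$, and we make no attempt to optimize $\mu$.

\subsection{Main difficulties and ideas of the proof}
Our starting point is the work of Bhakta, Ganguly, Karmakar and Mazumdar \cite{BGKM}. They combine the non-degeneracy of the Poincar\'e--Sobolev bubble on the hyperbolic space with a Palais--Smale decomposition to obtain quantitative stability. Following \cite{CFM,FG}, they insert it into the energy dissipation of the fast diffusion flow and obtain exponential convergence. They also transfer their estimates to a Euclidean problem by an isometric lifting.

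The same scheme applies here. Viewing $B$ as the Klein model of $\HN$ turns the Lyapunov functional of \eqref{NLW} into the Poincar\'e--Sobolev energy plus a kinetic term, and the profiles $\kappa(d,\cdot)$ into the bubbles. For $N=1$ this change of variables appears in \cite{MZ07}. If $f(u)=|u|^p$, all stationary solutions are non-negative, as observed for $N=1$ in \cite{MZ12}. They can therefore be classified with the help of \cite{MS}. Three obstacles remain.
\begin{itemize}
\item At a characteristic point the solution could split into several bubbles escaping to infinity, whereas \cite{BGKM} concerns one bubble. We prove a one-sided stability inequality around any number of positive bubbles (Proposition \ref{loj}). It gives the trajectory finite length, so that nothing can escape. The underlying fact, that bubbles of equal sign attract, is familiar from \cite{BC}. It is used in a similar way for the Yamabe flow in \cite{Br}, and for the damped Klein--Gordon equation in \cite{CMYZ}.
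\item The equation is of second order in time, so the dissipation does not control the gradient of the energy at a fixed time. We show that it does control it at time averages of the solution (Lemma \ref{average}).
\item The blow-up surface might contain null segments, and the local energy might tend to zero at a characteristic point. We exclude both in Proposition \ref{lower}.
\end{itemize}

Section \ref{pre} describes the lifting. Section \ref{ell} treats the stationary problem, and Section \ref{stab} the stability inequality. Section \ref{energy} contains the energy estimates for the flow. The theorems are proved in Section \ref{proofs}.

\section{Preliminaries on the wave equation and the hyperbolic space}\label{pre}

Unless we say otherwise, $f$ is either of the two nonlinearities and $u$ is a blow-up solution. We write $F(u)=uf(u)/(p+1)$, so that $F'=f$.

\subsection{The Cauchy problem}
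We use two standard consequences of the energy-subcritical local theory and the finite speed of propagation \cite{Al,LS,MZ05}.
\begin{itemize}
\item[(C1)] If $B'$ is a ball and $\overline{B'}\times[t_1,t_2]\subset D$, then $(u,\partial_tu)\in C([t_1,t_2];H^1(B')\times L^2(B'))$.
\item[(C2)] There is $\varepsilon_0>0$ such that $T(x_0)\ge t+r$ whenever $\overline{B(x_0,r)}\times\{t\}\subset D$ and
$$r^{2\beta-N}\int_{B(x_0,r)}\big(u^2+r^2|\nabla u|^2+r^2(\partial_tu)^2\big)(x,t)\dd x\le\varepsilon_0 .$$
\end{itemize}
Property (C2) is the rescaled form of existence up to time $1$ for small data.

We call $P=(x_0,T_0)$, with $T_0>0$, \emph{admissible} if
$$\{(x,t):0\le t<T_0,\ |x-x_0|\le T_0-t\}\subset D .$$
Every point of $D$ with $T_0>0$ is admissible. For admissible $P$ and $s\ge-\log T_0$, the function $w=w_P$ solves
\begin{equation}\label{eqw}
\ddot w-\mathcal Lw+\beta(\beta+1)w-f(w)+(2\beta+1)\dot w+2y\cdot\nabla\dot w=0,
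\end{equation}
where a dot denotes $\partial_s$ and $\mathcal Lw=\rho^{-1}\operatorname{div}\big(\rho\nabla w-\rho(y\cdot\nabla w)y\big)$. The functional
$$E_P(s)=\int_B\Big(\tfrac12\dot w^2+\tfrac12\big(|\nabla w|^2-(y\cdot\nabla w)^2\big)+\tfrac{\beta(\beta+1)}2w^2-F(w)\Big)\rho\dd y$$
satisfies the identity of Antonini and Merle \cite{AM,MZ03}
\begin{equation}\label{AM}
E_P(s_1)-E_P(s_2)=2\alpha\int_{s_1}^{s_2}\!\!\int_B\dot w^2\frac{\rho}{1-|y|^2}\dd y\dd s .
\end{equation}
It comes from multiplying \eqref{eqw} by $\rho\dot w$, and the sign of $F$ plays no role in it. From (C1) we also get:
\begin{itemize}
\item[(C3)] If $P$ is admissible and $s>-\log T_0$ is fixed, then $(w_{P'},\dot w_{P'})(s)\in H^1(B)\times L^2(B)$ and $E_{P'}(s)$ are defined and continuous in $P'$ near $P$.
\end{itemize}

\subsection{Lifting to the hyperbolic space}
We identify $B$ with the Klein model of $\HN$. The inverse metric is $(1-|y|^2)(\delta_{ij}-y_iy_j)$, the volume element is ${\rm d}V=(1-|y|^2)^{-(N+1)/2}{\rm d}y$, and
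\begin{equation}\label{cosh}
\cosh\dist(y,a)=\frac{1-a\cdot y}{\sqrt{1-|y|^2}\sqrt{1-|a|^2}} .
\end{equation}
Set $\lambda=\beta(N-1-\beta)=\frac{(N-1)^2}4-\alpha^2$. Since $\lambda$ lies below the spectrum of $-\Delta_{\HN}$,
$$\|v\|^2=\int_{\HN}(|\nabla_{\HN}v|^2-\lambda v^2)\dV$$
is an equivalent norm on $X=H^1(\HN)$. We denote by $\|\cdot\|_*$ the dual norm and by $\|\cdot\|_q$ the norm of $L^q(\HN)$. The Poincar\'e--Sobolev inequality gives $\|v\|_q\le C\|v\|$ for finite $q$ with $2\le q\le\frac{2N}{N-2}$. As $2<p+1<\frac{2N}{N-2}$, for every $\eta>0$
\begin{equation}\label{interp}
\|v\|_{p+1}^2\le\eta\|v\|^2+C_\eta\|v\|_2^2 .
\end{equation}
The functional
$$I(v)=\tfrac12\|v\|^2-\int_{\HN}F(v)\dV$$
is $C^2$ on $X$ and invariant under isometries, and $I'$ is Lipschitz on bounded sets.

Let $\varphi=(1-|y|^2)^{\beta/2}=(\cosh\dist(y,0))^{-\beta}$. It satisfies
$$-\Delta_{\HN}\varphi-\lambda\varphi=\beta(\beta+1)(1-|y|^2)\varphi .$$
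Hence, for $v=\varphi w$,
\begin{equation}\label{iso}
\begin{gathered}
\|v\|^2=\int_B\big(|\nabla w|^2-(y\cdot\nabla w)^2+\beta(\beta+1)w^2\big)\rho\dd y,\\
\|v\|_2^2=\int_B\frac{w^2\rho}{1-|y|^2}\dd y,\qquad\int_{\HN}F(v)\dV=\int_BF(w)\rho\dd y .
\end{gathered}
\end{equation}
The first formula is an integration by parts when $w$ is smooth on $\overline B$, the boundary term vanishing because $\alpha>0$. By density, $w\mapsto\varphi w$ is bounded from $H^1(B)$ to $X$.

For admissible $P$ we put $v=v_P=\varphi w_P$ and $J(s)=\int_B\dot w^2\rho\dd y$. Then $J\le\|\dot v\|_2^2$, the quantity $\|(w,\dot w)\|_{\mathcal H}^2$ is comparable to $\|v\|^2+J$, and
\begin{equation}\label{diss}
E_P=\tfrac12J+I(v),\qquad E_P(s_1)-E_P(s_2)=2\alpha\int_{s_1}^{s_2}\|\dot v\|_2^2\dd s .
\end{equation}
Apart from \eqref{diss}, we use the equation for $v$ only through the next lemma.

\begin{lemma}
Let $P$ be admissible, $\chi\in C_c^\infty((-\log T_0,\infty))$ and $\zeta\in L^2_{\rm loc}(X)\cap H^1_{\rm loc}(L^2(\HN))$. Then
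\begin{equation}\label{test}
\Big|\int\chi^2\langle I'(v),\zeta\rangle\dd s\Big|\le C\int\|\dot v\|_2\Big(\chi^2\|\dot\zeta\|_2+|\chi\dot\chi|\,\|\zeta\|_2+\chi^2\|\zeta\|\Big)\dd s .
\end{equation}
\end{lemma}

\begin{proof}
For a test function $\xi=\varphi\psi$ of $(y,s)$, equation \eqref{eqw} reads
$$\int\langle I'(v),\xi\rangle\dd s=\iint\dot w\Big(\dot\psi\rho-(2\beta+1)\psi\rho+2\operatorname{div}(y\psi\rho)\Big)\dd y\dd s .$$
We have
$$|\operatorname{div}(y\psi\rho)|\le|\nabla\psi|\rho+\frac{C|\psi|\rho}{1-|y|^2},\qquad(1-|y|^2)|\nabla\psi|^2\le|\nabla\psi|^2-(y\cdot\nabla\psi)^2 .$$
By Cauchy--Schwarz and \eqref{iso}, the right-hand side is at most $C\int\|\dot v\|_2(\|\dot\xi\|_2+\|\xi\|)\dd s$ in absolute value. By density this bound holds for $\xi=\chi^2\zeta$.
\end{proof}

\section{Classification, non-degeneracy and compactness for the stationary problem}\label{ell}

In this section a \emph{solution} is a critical point of $I$, that is, a function $W\in X$ with $-\Delta_{\HN}W-\lambda W=f(W)$. By \eqref{cosh}, the \emph{bubbles}
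$$U_a=\kappa_0(\cosh\dist(\cdot,a))^{-\beta}=\varphi\,\kappa(-a,\cdot),\qquad a\in\HN,$$
are solutions. We write $U=U_0$ and $E_0=I(U)>0$.

\subsection{Classification}
We rely on the following result of the moving plane method; see also \cite{ADG}.

\begin{theorema}[Mancini--Sandeep \cite{MS}]\label{thMS}
Let $N\ge2$, $\lambda<\frac{(N-1)^2}4$ and $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$. Every positive $W\in H^1(\HN)$ solving $-\Delta_{\HN}W-\lambda W=W^p$ is radial about some point.
\end{theorema}

Uniqueness is also proved in \cite{MS}, but for $N=2$ under a restriction on $\lambda$ which excludes part of {\bf (H)}. For our value of $\lambda$, a version of Obata's identity \cite{Ob} covers all cases.

\begin{proposition}\label{class}
Every non-negative solution $W\ne0$ is a bubble. If $f(u)=|u|^p$, every solution is non-negative.
\end{proposition}

\begin{proof}
If $f(u)=|u|^p$, testing with $W_-=\max(-W,0)$ gives $\|W_-\|^2+\|W_-\|_{p+1}^{p+1}=0$.

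Now let $W\ge0$, $W\neq0$. It is smooth and positive, and by Theorem \ref{thMS} we may assume that it is a function of $r=\dist(\cdot,0)$. Radial functions in $X$ are $O(e^{-(N-1)r/2})$. So $W$ solves a linear ODE whose coefficients converge exponentially fast to those of $W''+(N-1)W'+\lambda W=0$. The characteristic exponents are $-\beta$ and $-\frac{N-1}2+\alpha$, and the second is excluded by the decay of $W$. Thus $W\sim ce^{-\beta r}$ and $W'\sim-\beta ce^{-\beta r}$ with $c>0$.

Put $|y|=\sin\theta$, $\nu=2\beta+2>N$ and $m=\sin^{N-1}\theta\cos^{\nu-N}\theta$. From now on primes denote derivatives in $\theta\in(0,\pi/2)$. The function $w=W/\varphi$ is bounded between two positive constants, and
$$(mw')'=m\big(\beta(\beta+1)w-w^p\big).$$
Moreover $mw'=\sinh^{N-1}r\,(\varphi\,\partial_rW-W\partial_r\varphi)$ tends to $0$ at both endpoints. Integrating from each endpoint gives $w'=O(\sin\theta\cos\theta)$, and then $w''$ is bounded.

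Let $g=w^{-1/\beta}$ and $A=g''+\frac{m'}mg'$. The equation becomes $gA-\frac\nu2g'^2+\frac\nu2g^2=\frac1\beta$. Define
$$S_1=g''-\frac A\nu,\qquad S_2=g'\cot\theta-\frac A\nu,\qquad S_3=-g'\tan\theta-\frac A\nu ,$$
so that $S_1+(N-1)S_2+(\nu-N)S_3=0$. Differentiating the equation gives $A'/\nu+g'=S_1g'/g$. Since
$$-(m'/m)'=\nu-1+(N-1)\cot^2\theta+(\nu-N)\tan^2\theta,$$
we find
$$S_1'+\frac{m'}mS_1-(N-1)S_2\cot\theta+(\nu-N)S_3\tan\theta=(\nu-1)\Big(\frac{A'}\nu+g'\Big)=(\nu-1)\frac{S_1g'}g .$$
Consequently
$$\big(mg^{1-\nu}S_1g'\big)'=mg^{1-\nu}\big(S_1^2+(N-1)S_2^2+(\nu-N)S_3^2\big).$$
Integrating over $(0,\pi/2)$ produces no boundary terms, so $S_2=S_3=0$. This forces $g'=0$, and therefore $w=\kappa_0$.
\end{proof}

\subsection{Non-degeneracy}
For general $\lambda$ this is a result of Ganguly and Sandeep, recalled in \cite[Section 3]{BGKM}. Our case can be read off from the spectrum of $\mathcal L$, as in \cite{MZ16}.

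\begin{lemma}\label{nondeg}
The kernel of $I''(U)$ is spanned by $\varphi y_1,\dots,\varphi y_N$. It is the tangent space at $U$ to the family of bubbles.
\end{lemma}

\begin{proof}
With $\nu=2\beta+2$ we have $-\mathcal L=-\Delta+\sum y_iy_j\partial_{ij}+\nu\,y\cdot\nabla$. This operator is symmetric on polynomials in $L^2(\rho\dd y)$ and does not raise the degree. Hence it acts as multiplication by $j(j+\nu-1)$ on the space $\mathcal P_j$ of polynomials of degree $j$ orthogonal to those of lower degree.

Let $\varphi\psi$ be in the kernel. Since $(p-1)\beta(\beta+1)=\nu$, testing with $\varphi q$ for $q\in\mathcal P_j$ gives
$$\big(j(j+\nu-1)-\nu\big)\int_B\psi q\rho\dd y=0 .$$
Polynomials are dense in $L^2(\rho\dd y)$, so $\psi\in\mathcal P_1$. Finally $\partial_{a_l}U_a|_{a=0}=\beta\kappa_0\varphi y_l$.
\end{proof}

\subsection{Palais--Smale sequences}
The decomposition below is due to Bhakta and Sandeep \cite{BS} for the odd nonlinearity and $\lambda\geq0$. We recall the usual argument, which covers our setting.

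\begin{lemma}\label{PS}
Let $V_n$ be bounded in $X$, with $I'(V_n)\to0$ and $I(V_n)\to c$. Along a subsequence there are $k\ge0$, non-zero solutions $W_1,\dots,W_k$ and isometries $L_{i,n}$ such that
$$V_n-\sum_{i=1}^kW_i\circ L_{i,n}^{-1}\to0\ \mbox{ in }X,\qquad\dist(L_{i,n}0,L_{j,n}0)\to\infty\ \ (i\ne j),\qquad c=\sum_{i=1}^kI(W_i).$$
Moreover, every non-zero solution is either a bubble, or the negative of a bubble, or has energy at least $2E_0$. In particular $c\in\{0,E_0\}\cup[2E_0,\infty)$.
\end{lemma}

\begin{proof}
If $V_n\to0$ in $L^{p+1}$, then $\langle I'(V_n),V_n\rangle\to0$ gives $V_n\to0$ in $X$. Otherwise, cover $\HN$ by unit balls with bounded overlap to get
$$\|V_n\|_{p+1}^{p+1}\le C\|V_n\|^2\sup_{a\in\HN}\|V_n\|_{L^{p+1}(\{\dist(\cdot,a)<1\})}^{p-1}.$$
By Rellich's theorem there are isometries $L_n$ such that, along a subsequence, $V_n\circ L_n\to W\ne0$ weakly and a.e. The limit $W$ is a solution. By the Brezis--Lieb lemma, applied to $F$ in $L^1$ and to $f$ in $L^{(p+1)/p}$, the sequence $V_n-W\circ L_n^{-1}$ is again Palais--Smale, at the level $c-I(W)$. Its squared norm is $\|V_n\|^2-\|W\|^2+o(1)$.

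We iterate. Each remainder tends weakly to zero in all the previous frames, so the centers diverge from each other. The process stops because $\|W\|^2\le\|W\|_{p+1}^{p+1}\le C\|W\|^{p+1}$ bounds $\|W\|$ from below.

By Proposition \ref{class}, the second assertion needs proof only for odd $f$. Let
$$S=\inf_{v\neq0}\frac{\|v\|^2}{\|v\|_{p+1}^2},\qquad c_0=\frac{p-1}{2(p+1)}S^{\frac{p+1}{p-1}} .$$
Testing with $W_\pm$ shows that non-zero solutions have energy at least $c_0$, and sign-changing ones at least $2c_0$. Ekeland's principle gives a bounded Palais--Smale sequence at the level $c_0$. Its decomposition must consist of a single solution, of one sign. Hence $c_0=E_0$ by Proposition \ref{class}.
\end{proof}

\section{A one-sided stability inequality for sums of bubbles}\label{stab}

\begin{proposition}\label{loj}
For every $k\ge1$ there are $\eta_k,C_k>0$ with the following property. If $\dist(a_i,a_j)\ge1/\eta_k$ for $i\ne j$ and $\|V-\sum_{i=1}^kU_{a_i}\|\le\eta_k$, then
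$$I(V)-kE_0\le C_k\|I'(V)\|_*^2 .$$
\end{proposition}

\begin{proof}
Arguing by contradiction, it suffices to consider a sequence $V=V_n$, $a_i=a_{i,n}$ for which the hypotheses hold with $1/n$ in place of $\eta_k$. We must prove the inequality along a subsequence, with a constant independent of $n$. We omit the index $n$.

\medskip\noindent
{\bf Step 1: Reduction to a sum of bubbles.} Minimize $\|V-\sum U_{a_i'}\|$ over all $a_i'$ with $\dist(a_i',a_i)\le1$. The minimum is $o(1)$ and the centers are far apart, so the minimizers satisfy $\dist(a_i',a_i)\to0$. Rename them $a_i$, and put
$$U_i=U_{a_i},\qquad\sigma=\sum_iU_i,\qquad z=V-\sigma .$$
Then $\|z\|\to0$, and $z$ is orthogonal in $X$ to the tangent space to the family of bubbles at each $U_i$.

We claim that $\|I''(\sigma)z\|_*\ge c\|z\|$ for large $n$. If not, $\hat z=z/\|z\|$ satisfies $I''(\sigma)\hat z\to0$ along a subsequence. Take isometries $L_i$ with $L_i0=a_i$. Since $\sigma\circ L_i\to U$ locally uniformly, any weak limit of $\hat z\circ L_i$ lies in the kernel of $I''(U)$. By Lemma \ref{nondeg} it is also orthogonal to this kernel, so it vanishes. As $U$ tends to zero at infinity, Rellich's theorem gives $\int U_i^{p-1}\hat z^2\dV\to0$ for each $i$. This contradicts
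$$1=\langle I''(\sigma)\hat z,\hat z\rangle+p\int\sigma^{p-1}\hat z^2\dV .$$

Now $I'(V)=I'(\sigma)+I''(\sigma)z+O(\|z\|^{\min(p,2)})$. The claim yields $\|z\|\le C(\|I'(V)\|_*+\|I'(\sigma)\|_*)$, and hence
\begin{equation}\label{red}
I(V)\le I(\sigma)+\|I'(\sigma)\|_*\|z\|+C\|z\|^2\le I(\sigma)+C\|I'(\sigma)\|_*^2+C\|I'(V)\|_*^2 .
\end{equation}
If $k=1$, then $I(\sigma)=E_0$ and $I'(\sigma)=0$, and we are done. Let $k\ge2$.

\medskip\noindent
{\bf Step 2: Interaction integrals.} For fixed $1\le b<\frac{p+1}2$ we claim that
\begin{equation}\label{inter}
\int U_i^{p+1-b}U_j^b\dV\asymp e^{-b\beta\dist(a_i,a_j)} .
\end{equation}
We may take $a_i=0$ and $a_j=(\xi,0,\dots,0)$ with $0\le\xi<1$. Integrating out $y_2,\dots,y_N$, we see that the left-hand side equals
$$C(\cosh\dist(a_i,a_j))^{-b\beta}\int_{-1}^1(1-\xi y_1)^{-b\beta}(1-y_1^2)^\beta\dd y_1 .$$
We have $\frac12(1-y_1)\le1-\xi y_1\le2$ and $b\beta<\beta+1$. So the last integral is bounded above and below uniformly in $\xi$.

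\medskip\noindent
{\bf Step 3: Attraction.} Fix $b$ with $1<b<\min\{\frac{p+1}2,\frac{p+1}p\}$. In particular $b<\min(p,2)$. For $t_1,\dots,t_k\ge0$ we have
$$\Big|\Big(\sum t_i\Big)^{p+1}-\sum t_i^{p+1}-(p+1)\sum_{i\ne j}t_i^pt_j\Big|+\Big|\Big(\sum t_i\Big)^p-\sum t_i^p\Big|^{\frac{p+1}p}\le C\sum_{i\ne j}t_i^{p+1-b}t_j^b .$$
Indeed, let $t_1$ be the largest of the $t_i$ and $t'=\sum_{j\ge2}t_j$. By Taylor's formula the first term is at most $C(t_1^{p-1}t'^2+t_1t'^p)$, and the second is at most $C(t_1^{p-1}t')^{(p+1)/p}$. Both are $O(t_1^{p+1-b}t'^b)$.

Let $\ell=\min_{i\ne j}\dist(a_i,a_j)$, which tends to infinity, and $Q=\sum_{i\ne j}\int U_i^pU_j\dV$. By \eqref{inter}, $Q\ge ce^{-\beta\ell}$. Since $\|\sigma\|^2=k\|U\|^2+Q$, the pointwise inequality and \eqref{inter} give
$$I(\sigma)=kE_0-\tfrac12Q+O(e^{-b\beta\ell}),\qquad\|I'(\sigma)\|_*^2\le C\Big\|\sigma^p-\sum U_i^p\Big\|_{\frac{p+1}p}^2\le Ce^{-b\beta\ell}.$$
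In the second estimate we used $\frac{2p}{p+1}>1$. As $b>1$, we get $I(\sigma)+C\|I'(\sigma)\|_*^2\le kE_0$ for large $n$. Together with \eqref{red} this completes the proof.
\end{proof}

\begin{corollary}\label{loj1}
For every $K>0$ there is $\eta>0$ such that $I(V)-E_0\le C_1\|I'(V)\|_*^2$ whenever $\|V\|\le K$ and $|I(V)-E_0|+\|I'(V)\|_*\le\eta$.
\end{corollary}

\begin{proof}
By Lemma \ref{PS}, for small $\eta$ the function $V$ is within $\eta_1$ of some $\pm U_a$. The minus sign can occur only for odd $f$, in which case $I$ is even. Apply Proposition \ref{loj} with $k=1$.
\end{proof}

\section{Energy estimates and a lower bound at every blow-up point}\label{energy}

\subsection{A priori bounds}
The proof of the next lemma adapts the estimates of \cite{MZ03}, including the use of the exponent $\frac{p+3}2$. The vertex is not assumed to be non-characteristic.

\begin{lemma}\label{bounds}
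Let $P=(x_0,T_0)$ be admissible, $s_0\ge-\log T_0$ and $M\geq E_P(s_0)$.
\begin{itemize}
\item[(a)] $E_P(s)\ge0$ for all $s\geq-\log T_0$.
\item[(b)] If $\chi\in C_c^\infty((s_0,\infty))$, then $\int\chi^2(\|v\|^2+\|v\|_{p+1}^{p+1})\dd s\le C_\chi M$. The constant is unchanged when $\chi$ is translated.
\item[(c)] For $s\ge s_0+1$ we have $\|v(s)\|^2+J(s)\le K(M)^2$. Here $K$ is non-decreasing, depends only on $N$ and $p$, and $K(M)\to0$ as $M\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $P\in D$, then (C1) and scaling give
$$\int_B\big(|\nabla w|^2+|w|^{p+1}+(\dot w+\beta w+y\cdot\nabla w)^2\big)\dd y=O(e^{-(2\alpha+1)s}).$$
So $E_P(s)\to0$ as $s\to\infty$, and $E_P\ge0$ by monotonicity. The general case follows from (C3), by approaching $P$ from below.

(b) By (a) and \eqref{diss}, $\int_{s_0}^\infty\|\dot v\|_2^2\dd s\le M/(2\alpha)$. Let $Y^2=\int\chi^2\|v\|^2\dd s$. For each $\zeta\in\{v,v_+,v_-\}$, the right-hand side of \eqref{test} is at most $C_\chi(M+\sqrt M\,Y)$. We have
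$$\tfrac{p-1}2\|v\|^2=(p+1)I(v)-\langle I'(v),v\rangle,\qquad I(v)\le M .$$
So the choice $\zeta=v$ gives $Y^2\le C_\chi M$. For either nonlinearity,
$$\langle I'(v),v_+\rangle=\|v_+\|^2-\|v_+\|_{p+1}^{p+1},\qquad\big|\langle I'(v),v_-\rangle+\|v_-\|^2\big|=\|v_-\|_{p+1}^{p+1} ,$$
and the sign inside the absolute value does not depend on $s$. The choices $\zeta=v_\pm$ therefore give the bound on $\|v\|_{p+1}^{p+1}$.

(c) Let $q=\frac{p+3}2\in(2,p+1)$. We have
$$\|v\|_q^q\le\|v\|_2^2+\|v\|_{p+1}^{p+1},\qquad\Big|\frac{\rm d}{{\rm d}s}\|v\|_q^q\Big|\le q\|v\|_{p+1}^{(p+1)/2}\|\dot v\|_2 .$$
Using (b) with $\chi=1$ on $[s-\frac12,s+\frac12]$, we obtain $\|v(s)\|_q^q\le CM$.

Take $r=\frac{2N}{N-2}$ if $N\ge3$, and $r$ large if $N=2$. H\"older's inequality between $L^q$ and $L^r$ gives
$$\|v\|_{p+1}^{p+1}\le C\|v\|_q^{p+1-\gamma}\|v\|^\gamma,\qquad\gamma=\frac{r(p-1)}{2(r-q)} .$$
Hypothesis {\bf (H)} gives $\gamma<2$. The assertion now follows from $\|v\|^2+J\le2M+C\|v\|_{p+1}^{p+1}$.
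\end{proof}

\subsection{Time averages}
Fix $\chi_0\in C_c^\infty((0,1))$ with $\int\chi_0^2=1$. For admissible $P$, put
$$V(s)=\int\chi_0(s'-s)^2v(s')\dd s',\qquad\delta(s)^2=\int_s^{s+1}\|\dot v\|_2^2\dd s'=\frac{E_P(s)-E_P(s+1)}{2\alpha}.$$

\begin{lemma}\label{average}
In the setting of Lemma \ref{bounds}, for $s\ge s_0+1$ we have $\|V(s)\|\le K(M)$ and
$$\|V(s)-v(s)\|_2\le\delta(s),\qquad\|I'(V(s))\|_*\le C\delta(s),\qquad|E_P(s)-I(V(s))|\le C\delta(s)^2 ,$$
where $C=C(N,p,M)$.
\end{lemma}

\begin{proof}
Fix $s$ and write $\chi=\chi_0(\cdot-s)$, $V=V(s)$, $\delta=\delta(s)$, $z(s')=v(s')-V$. On $[s,s+1]$ we have $\|z\|_2\le\delta$ and $\|v\|\le K(M)$. Also $\int\chi^2z\dd s'=0$. By \eqref{interp},
$$\langle I'(v)-I'(V),z\rangle\ge\|z\|^2-C\|z\|_{p+1}^2\ge\tfrac12\|z\|^2-C\delta^2 .$$
Multiply by $\chi^2$ and integrate. The term containing $I'(V)$ drops out, and \eqref{test} with $\zeta=z$ gives
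$$\int\chi^2\|z\|^2\dd s'\le C\delta^2+C\delta\Big(\int\chi^2\|z\|^2\dd s'\Big)^{1/2}.$$
Hence $\int\chi^2\|z\|^2\dd s'\le C\delta^2$.

Next, \eqref{test} with $\zeta$ independent of time gives $\|\int\chi^2I'(v)\dd s'\|_*\le C\delta$. Since $\|I'(v)-I'(V)\|_*\le C\|z\|$, we get $\|I'(V)\|_*\le C\delta$.

Finally, $I(v)=I(V)+\langle I'(V),z\rangle+O(\|z\|^2)$, and the linear term has mean zero. As $J\le\|\dot v\|_2^2$, it follows that $\int\chi^2E_P\dd s'=I(V)+O(\delta^2)$. The oscillation of $E_P$ on $[s,s+1]$ is $2\alpha\delta^2$, which gives the last estimate.
\end{proof}

Since $E_P$ decreases to a limit $E_P(\infty)\ge0$, we have $\delta(s)\to0$. Thus $V(s_n)$ is a bounded Palais--Smale sequence at the level $E_P(\infty)$ whenever $s_n\to\infty$. By Lemma \ref{PS},
\begin{equation}\label{levels}
E_P(\infty)\in\{0,E_0\}\cup[2E_0,\infty).
\end{equation}

\subsection{The energy does not vanish at blow-up points}
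The covering argument and the sliding cone in the first two steps below follow \cite{MZ05,MZ08}.

\begin{proposition}\label{lower}
For every $x_0\in\R^N$, the vertex $(x_0,T(x_0))$ is admissible and $E_{x_0}(\infty)\ge E_0$.
\end{proposition}

\begin{proof}
Write $P_0=(x_0,T_0)$ with $T_0=T(x_0)$. Note that $P_0$ fails to be admissible exactly when $T(x)=T_0-|x-x_0|$ for some $x\ne x_0$. As $T$ is $1$-Lipschitz, this equality then holds on the whole segment from $x$ to $x_0$.

\medskip\noindent
{\bf Step 1: Non-characteristic points.} Suppose that $T(x)\ge T_0-\theta|x-x_0|$ near $x_0$, with $0<\theta<1$. By the remark above, $P_0$ is admissible. In view of \eqref{levels} we only need to exclude $E_{P_0}(\infty)=0$. Assume this holds. Given $M>0$, choose $s_0>-\log T_0$ with $E_{P_0}(s_0)<M$.

Fix $R>1$ with $\theta R<1$ and put $c=(1-\theta R)/2$. Let $r>0$ be small and $t=T_0-r$. If $|x-x_0|\le Rr$, then $T(x)\ge t+2cr$, so $P=(x,t+cr)\in D$. By (C3), $E_P(s_0)<M$ once $r$ is small enough. Lemma \ref{bounds}(c) at $s=-\log(cr)$ gives
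$$r^{2\beta-N}\int_{B(x,cr/2)}\big(u^2+r^2|\nabla u|^2+r^2(\partial_tu)^2\big)(x',t)\dd x'\le C_\theta K(M)^2 .$$
The ball $B(x_0,Rr)$ is covered by a number of these balls which does not depend on $r$ or $M$. If $M$ is small, (C2) yields $T(x_0)\ge t+Rr>T_0$, a contradiction.

\medskip\noindent
{\bf Step 2: Admissible points.} Let $P_0$ be admissible and $r>0$. Then $T(x)>T_0-r$ on the sphere $|x-x_0|=r$. So for some $\theta\in(0,1)$, the function $T(x)+\theta|x-x_0|$ exceeds $T_0$ on this sphere. Its minimum over the closed ball is therefore attained at an interior point $x_r$.

By the triangle inequality, $T(x)\ge T(x_r)-\theta|x-x_r|$ near $x_r$. Step 1 gives $E_{x_r}(s)\ge E_0$ for all $s$. Letting $r\to0$ and using (C3), we get $E_{x_0}(s)\ge E_0$ for all $s>-\log T_0$.

\medskip\noindent
{\bf Step 3: Every blow-up point is admissible.} Suppose that $P_0$ is not. The set of points of the graph of $T$ in the closed backward light cone of $P_0$ is compact. Let $P_1=(x_1,T_1)$ be a point of this set with least time. Then $P_1$ is admissible, $T_1>0$, and $h=T_0-T_1=|x_0-x_1|>0$.

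For a vertex $P=(\bar x,\bar T)$ let $\tau_P^2=(\bar T-t)^2-|x-\bar x|^2$. A change of variables shows that
\begin{equation}\label{cv}
\int\|v_P(s)\|_{p+1}^{p+1}\dd s=\iint_{\{|x-\bar x|<\bar T-t\}}|u|^{p+1}\tau_P^{2\alpha}\dd x\dd t
\end{equation}
over corresponding ranges of $s$ and $t$.

For $T'<T_0$, the vertex $P'=(x_0,T')$ lies in $D$. The energy $E_{P'}(-\log T')$ is computed from the initial data, so it stays bounded as $T'\nearrow T_0$. Apply Lemma \ref{bounds}(b) to $P'$, with a fixed $\chi\in C_c^\infty((-\log T_0,\infty))$ equal to $1$ near $-\log h$. By \eqref{cv} and Fatou's lemma, there is $\eta>0$ such that $|u|^{p+1}\tau_{P_0}^{2\alpha}$ is integrable over the part of the open cone of $P_0$ where $|t-T_1|<\eta$.

Now write a point of the open cone of $P_1$ as $(x_1+e^{-s}y,T_1-e^{-s})$, and let $x_0=x_1+h\omega$ with $|\omega|=1$. Then
$$\tau_{P_0}^2=e^{-2s}(1-|y|^2)+2he^{-s}(1+y\cdot\omega)\ge he^{-s}(1-|y|^2)=he^s\tau_{P_1}^2 .$$
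Hence $\int^\infty e^{\alpha s}\|v_{P_1}(s)\|_{p+1}^{p+1}\dd s<\infty$. So the averages $V(s)$ at $P_1$ tend to zero in $L^{p+1}$. Since $I'(V(s))\to0$, they tend to zero in $X$, and $E_{P_1}(\infty)=0$. This contradicts Step 2.
\end{proof}

\section{Convergence to a single bubble: Proofs of Theorems \ref{main1} and \ref{main2}}\label{proofs}

We first show that a stability inequality along the flow implies exponential convergence. This is the analogue of the argument for fast diffusion in \cite[Section 6]{BGKM}.

\begin{lemma}\label{decay}
Let $P=(x_0,T_0)$ be admissible, $s_1\ge1-\log T_0$ and $E_P(s_1-1)\le M$. Suppose that
\begin{equation}\label{Lflow}
I(V(s))-E_P(\infty)\le C_0\|I'(V(s))\|_*^2\qquad\mbox{for all }s\ge s_1 .
\end{equation}
Then there is a critical point $W$ of $I$ with $I(W)=E_P(\infty)$ and
$$\|v(s)-W\|^2+J(s)\le Ce^{-2\mu(s-s_1)}\qquad\mbox{for all }s\ge s_1 .$$
The constants $C$ and $\mu\in(0,1)$ depend only on $N$, $p$, $M$ and $C_0$.
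\end{lemma}

\begin{proof}
Let $\mathcal E(s)=E_P(s)-E_P(\infty)\ge0$. By Lemma \ref{average} and \eqref{Lflow},
$$\mathcal E(s)\le C\delta(s)^2\le C'\big(\mathcal E(s)-\mathcal E(s+1)\big),$$
where we may take $C'>1$. Thus $\mathcal E(s+1)\le(1-1/C')\mathcal E(s)$, and $\mathcal E(s)\le Ce^{-2\mu(s-s_1)}$. Consequently
$$\int_s^\infty\|\dot v\|_2\dd s'\le\sum_{j\ge0}\delta(s+j)\le Ce^{-\mu(s-s_1)} .$$
So $v(s)$ converges in $L^2(\HN)$ at this rate, to a limit $W$.

The averages $V(s)$ converge to $W$ in $L^2$ as well. Being bounded in $X$, they converge weakly in $X$ and, by \eqref{interp}, strongly in $L^{p+1}$. Since $I'(V(s))\to0$, we get $I'(W)=0$ and $\|V(s)\|\to\|W\|$. Hence $V(s)\to W$ in $X$ and $I(W)=E_P(\infty)$.

Finally put $z=v(s)-W$. Expanding $I$ at $W$ and using \eqref{interp}, we obtain
$$\mathcal E(s)\ge\tfrac12J+\tfrac12\|z\|^2-C\|z\|_{p+1}^2\ge\tfrac12J+\tfrac14\|z\|^2-C\|z\|_2^2 .$$
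This gives the stated estimate.
\end{proof}

\medskip\noindent
{\bf Proof of Theorems \ref{main1} and \ref{main2}.}
Let $x_0$ be any point if $f(u)=|u|^p$, and a point satisfying \eqref{sign} if $f(u)=|u|^{p-1}u$. It is enough to prove (a) and (b) in a neighborhood of $x_0$, with $\mu$ depending only on $N$ and $p$. By Proposition \ref{lower}, all vertices $(x,T(x))$ are admissible and $E_x(\infty)\ge E_0$.

\medskip\noindent
{\bf Step 1: There is exactly one bubble at $x_0$.} Let $s_n\to\infty$ and apply Lemma \ref{PS} to the averages $V(s_n)$ at $x_0$. Each $W_i$ is non-negative. For $f(u)=|u|^p$ this is part of Proposition \ref{class}. In the other case \eqref{sign} gives $V(s_n)\ge-o(1)$ uniformly on $\HN$, and $W_i$ is the weak limit of $V(s_n)\circ L_{i,n}$. So along a subsequence
\begin{equation}\label{multi}
V(s_n)=\sum_{i=1}^kU_{a_{i,n}}+o(1)\ \mbox{ in }X,\qquad\dist(a_{i,n},a_{j,n})\to\infty\ \ (i\neq j).
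\end{equation}
The number $k=E_{x_0}(\infty)/E_0\ge1$ does not depend on the sequence. It follows that $V(s)$ satisfies the hypotheses of Proposition \ref{loj} for all large $s$. Hence \eqref{Lflow} holds for some $s_1$.

By Lemma \ref{decay}, $V(s)$ converges in $X$. In \eqref{multi}, no center can then go to infinity, so $k=1$. We conclude that $E_{x_0}(\infty)=E_0$ and that $v_{x_0}(s)$ converges to a bubble.

\medskip\noindent
{\bf Step 2: Uniform convergence near $x_0$.} Let $0<\eta'<\min(1,E_0)$ be small. Choose $s_1>1-\log T(x_0)$ with $E_{x_0}(s_1-1)<E_0+\eta'$. By (C3) and Proposition \ref{lower}, there is a ball $O$ around $x_0$ such that
$$E_0\le E_x(s)<E_0+\eta'\qquad\mbox{for all }x\in O,\ s\ge s_1-1 .$$
By \eqref{levels}, $E_x(\infty)=E_0$ on $O$. Also $\delta(s)^2\le\eta'/(2\alpha)$.

Use Lemma \ref{average} with $M=E_0+1$. If $\eta'$ is small, depending only on $N$ and $p$, then Corollary \ref{loj1} applies to the averages $V(s)$ at every $x\in O$ and $s\ge s_1$. So Lemma \ref{decay} applies with constants depending only on $N$ and $p$:
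\begin{equation}\label{unif}
\|v_x(s)-W_x\|^2+J_x(s)\le Ce^{-2\mu(s-s_1)}\qquad\mbox{for all }x\in O,\ s\ge s_1 .
\end{equation}
This fixes $\mu$. Since $I(W_x)=E_0$, Lemma \ref{PS} shows that $W_x=\pm U_{-d(x)}$ for some $d(x)\in B$.

By (C3) and \eqref{unif}, the map $x\mapsto W_x\in X$ is a uniform limit of continuous maps, so it is continuous. The sets $\{U_a\}$ and $\{-U_a\}$ are disjoint and closed in $X$, and $a\mapsto U_a$ is a homeomorphism onto its image. By Step 1 the sign is therefore $+$ throughout $O$, and $d$ is continuous. After shrinking $O$ we have $\sup_O|d|<1$. In view of \eqref{iso}, estimate \eqref{unif} is assertion (b) with $d(x)$ in place of $\nabla T(x)$.

\medskip\noindent
{\bf Step 3: Regularity of $T$.} For $x\in O$ consider the affine function
$$A_x(\xi,t)=\gamma(x)\big(T(x)-t+d(x)\cdot(\xi-x)\big),\qquad\gamma=(1-|d|^2)^{-1/2} .$$
In the original variables, \eqref{unif} implies that for $t=T(x)-r$ and all small $r>0$,
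\begin{equation}\label{orig}
\|u(\cdot,t)-\kappa_0A_x(\cdot,t)^{-\beta}\|_{L^2(B(x,r/2))}\le Cr^{\frac N2-\beta+\mu},
\end{equation}
uniformly in $x\in O$.

Let $x,x'\in O$ with $h=|x-x'|$ small, and take $t=T(x)-10h$. Then $9h\le T(x')-t\le11h$. So the ball $B(x,h)$ is contained in the balls appearing in \eqref{orig} for both $x$ and $x'$. On $B(x,h)$, the functions $A_x(\cdot,t)$ and $A_{x'}(\cdot,t)$ take values in $[7h,Ch]$. Comparing the two estimates \eqref{orig} and using the mean value theorem, we get
$$\|A_x(\cdot,t)-A_{x'}(\cdot,t)\|_{L^2(B(x,h))}\le Ch^{\frac N2+1+\mu} .$$
The difference is an affine function of $\xi$. Hence its gradient is $O(h^\mu)$, and its value at $\xi=x$ is $O(h^{1+\mu})$.

The first fact says that $|\gamma(x)d(x)-\gamma(x')d(x')|\le Ch^\mu$. Both $d$ and $\gamma$ are Lipschitz functions of the vector $\gamma d$, so
$$|d(x)-d(x')|+|\gamma(x)-\gamma(x')|\le Ch^\mu .$$
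The second fact says that
$$\big|10h\,\gamma(x)-\gamma(x')\big(10h+T(x')-T(x)+d(x')\cdot(x-x')\big)\big|\le Ch^{1+\mu}.$$
Combining the two, we obtain
$$|T(x)-T(x')-d(x')\cdot(x-x')|\le C|x-x'|^{1+\mu} .$$
Thus $T$ is of class $C^{1,\mu}$ near $x_0$, with $\nabla T=d$ and $|\nabla T|<1$. This proves (a) and completes the proof of (b). \hfill$\square$

\medskip\noindent
{\bf Proof of Corollary \ref{cor}.}
If $u_0\ge0$ and $u_1\ge|\nabla u_0|$, the free wave is non-negative by Kirchhoff's formula, applied after mollification and, for $N=2$, with a dummy third variable. By Theorem \ref{main2} it remains to show that $u\ge0$ whenever the free wave is non-negative.

Fix a backward light cone with vertex in $D$. Let $Y(t)$ be the $L^{2p}$ norm of $u_-$ on its section at time $t$. Under {\bf (H)} with $N\le3$ we have $H^1\subset L^{2p}$, so $Y$ is bounded. The forward fundamental solution $G$ is a non-negative measure. By Duhamel's formula, $u_-\le G*u_-^p$ in the cone. The energy inequality then gives $Y(t)\le C\int_0^tY(t')^p\dd t'$, and $Y\equiv0$ by Gronwall's lemma. \hfill$\square$

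\end{document}
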